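# The two-phase problem for harmonic measure in VMO, without flatness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tolsa and Toro proved that a sufficiently Reifenberg flat two-sided NTA domain satisfies $\log(d\omega^-/d\omega^+)\in\mathrm{VMO}(\omega^+)$ if and only if it is chord-arc with normal in VMO. We remove the flatness hypothesis. The VMO condition always implies the chord-arc condition, and we characterize it geometrically in terms of harmonic polynomials. For Ahlfors regularity and uniform rectifiability we also remove the NTA hypothesis: porosity of the boundary, which is necessary, is sufficient.

## 1. Introduction

Let $n\ge1$, and let $\Omega^\pm\subset\mathbb R^{n+1}$ be disjoint domains with a common compact boundary $F$. Let $\omega^\pm$ be their harmonic measures with fixed poles, and put $\sigma=\mathcal H^n|_F$. When they exist, write $h=d\omega^-/d\omega^+$ and $k^\pm=d\omega^\pm/d\sigma$, and let $N$ be the inner unit normal of $\Omega^+$.

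The set $F$ is *Ahlfors regular* if $\sigma(B(x,r))\approx r^n$ for $x\in F$ and $r\le\operatorname{diam}F$. A *chord-arc domain* is an NTA domain with Ahlfors regular boundary. Other standard terms are as in [TT].

### Known results

Suppose first that $\Omega^\pm$ are complementary NTA domains. Building on [KT3] and [PT], Tolsa and Toro [TT] proved the following.

> If $\Omega^+$ is bounded and $\delta$-Reifenberg flat with $\delta$ small, then $\log h\in \mathrm{VMO}(\omega^+)$ if and only if $\Omega^+$ is chord-arc and $N\in \mathrm{VMO}(\sigma)$.

Tolsa [To2] later showed that vanishing Reifenberg flatness together with $N\in\mathrm{VMO}(\omega^+)$ does not suffice.

Without flatness, $\log h\in\mathrm{VMO}(\omega^+)$ permits singularities such as the cone $x_1^2+x_2^2=x_3^2+x_4^2$. Blow-ups of $F$ are then zero sets of harmonic polynomials [KT3], and the singular set has Minkowski dimension at most $n-2$ [BET1]. A local version of [TT] applies at flat points, as noted in [BET3]. These results do not give Ahlfors regularity near singular points. For Hölder continuous $\log h$, see [En, BET2, Mc].

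For general domains, mutual absolute continuity implies that $\omega^\pm$ are rectifiable measures [AMT1, AMTV], but it gives no bound on $\sigma$. Even for two-sided NTA domains with $\omega^-\in A_\infty(\omega^+)$, the measure $\sigma$ need not be $\sigma$-finite [AMT2]. Azzam and Mourgoglou [AM] extended the description of tangent measures under VMO conditions to non-NTA domains, and obtained pointwise doubling where tangent measures exist.

### New results

For a nonconstant harmonic polynomial $P$, put $N_P=\nabla P/|\nabla P|$. This is defined $\mathcal H^n$-a.e. For $x\in F$ set
$$
\mathrm{ex}_d(x,r)=\inf_P\left(\frac{|(\Omega^+\triangle\{P>0\})\cap B(x,r)|}{r^{n+1}}+\frac1{r^n}\int_{B(x,r)}|N-N_P|\,d\sigma\right),
$$
where $P$ ranges over nonconstant harmonic polynomials of degree at most $d$ with $P(x)=0$.

**Theorem A.** *Let $\Omega^+$ be a bounded NTA domain whose exterior $\Omega^-$ is NTA. The following are equivalent.*

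*(a) $\omega^+$ and $\omega^-$ are mutually absolutely continuous and $\log h\in\mathrm{VMO}(\omega^+)$.*

*(b) $\Omega^+$ is chord-arc, and $\lim_{r\to0}\sup_{x\in F}\mathrm{ex}_d(x,r)=0$ for some $d$.*

The Tolsa–Toro equivalence quoted above corresponds to $d=1$; see the end of §5.

For arbitrary domains we express the VMO condition through total variation. For balls $B$ centered on $F$, put
$$
\gamma(B)=\left|\frac{\omega^+}{\omega^+(B)}-\frac{\omega^-}{\omega^-(B)}\right|(B),\qquad \gamma_*=\limsup_{r\to0}\,\sup_{x\in F}\gamma(B(x,r)).
$$
If $h$ exists and $h_B$ is its $\omega^+$-mean on $B$, then $\gamma(B)$ is the mean of $|h/h_B-1|$. Hence $\gamma_*=0$ whenever $\log h$ is continuous. By the John–Nirenberg inequality, $\gamma_*=0$ also holds whenever $\omega^+$ is doubling and $\log h\in \mathrm{VMO}(\omega^+)$.

We call $F$ *$\kappa$-porous in $U$* if every ball $B(y,\rho)\subset U$ contains a ball of radius $\kappa\rho$ missing $F$. A property holds *near $x$* if it holds with uniform constants for the balls in some neighborhood of $x$.

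**Theorem B.** *Let $\Omega^\pm$ be any disjoint domains with common compact boundary $F$, and suppose $\gamma_*=0$. For $x\in F$ the following are equivalent.*

*(i) $\limsup_{r\to0}r^{-s}\omega^+(B(x,r))>0$ for some $s<\infty$.*

*(ii) $F$ is porous near $x$.*

*(iii) $\omega^+$ is doubling near $x$.*

*(iv) $F$ is Ahlfors regular near $x$.*

*Such points form a relatively open subset of $F$ of full $\omega^\pm$-measure. Near each of them, both domains have corkscrew balls, $\omega^\pm\ll\sigma$, and $k^\pm$ satisfy reverse Hölder inequalities with every finite exponent. If all points of $F$ are of this kind, then $F$ is uniformly rectifiable and $\omega^\pm\in A_\infty(\sigma)$.*

I do not know whether the exceptional set can be nonempty.

Both theorems rest on a local quantitative result, in which the oscillation need only be small.

**Definition.** An *$\varepsilon$-pair* in an open set $U$ consists of nonnegative subharmonic functions $u^\pm$ with the following properties:

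- $u^+u^-=0$ a.e.;
- the measures $\mu^\pm=\Delta u^\pm$ have the same support $F$;
- for every *admissible* ball $B$, meaning one centered on $F$ with $\overline B\subset U$,
$$
\left|\frac{\mu^+}{\mu^+(B)}-\frac{\mu^-}{\mu^-(B)}\right|(B)\le\varepsilon. \tag{1.1}
$$

We call $\mu^+$ *$D$-doubling* if $\mu^+(2B)\le D\mu^+(B)$ whenever $B$ is centered on $F$ and $4B\subset U$.

**Theorem C.** *Given $1<p<\infty$, $D\geq1$ and $\kappa>0$, there are $\varepsilon,K,C>0$, depending only on these and $n$, with the following property. Let $u^\pm$ be an $\varepsilon$-pair in $U$, and assume either that $\mu^+$ is $D$-doubling or that $F$ is $\kappa$-porous in $U$. Then $\mu^\pm=k^\pm\sigma$. Moreover, for every ball $B$ of radius $r$ centered on $F$ with $KB\subset U$,*
$$
C^{-1}r^n\le\sigma(B)\le Cr^n,\qquad \Big(r^{-n}\int_B(k^\pm)^p\,d\sigma\Big)^{1/p}\le Cr^{-n}\mu^\pm(B),
$$
*and each set $B\cap\{u^\pm>0\}$ contains a ball of radius $r/C$.*

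### Method

As in [KT3], a suitably normalized difference $u=u^+-u^-$ is almost harmonic. We stop when the Riesz transform or the density of $\Delta u$ ceases to be small, and count the stopping balls by a weak $(1,1)$ inequality on a Lipschitz graph. The critical set of the approximating harmonic function is absorbed into the stopping balls. A weighted maximum argument derives doubling from porosity.

Riesz transforms were used for two-phase problems in [BH, AMT1, PT]. The stopping-time construction of graphs goes back to [DS], and the iteration over stopping balls follows [TT].

## 2. A priori estimates

Balls are open, and $B_r=B(0,r)$. In §§2–4, constants depend only on $n$ unless stated otherwise. Let $E$ be the fundamental solution, $\Delta E=\delta_0$. For a pair, write
$$
u=u^+-u^-,\qquad \nu=\Delta u=\mu^+-\mu^-.
$$
Positive and negative parts of a function $w$ are written $w^\pm$. The class of $\varepsilon$-pairs is invariant under similarities, and under multiplication of $u^+$ and $u^-$ by *separate* positive constants.

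We record three elementary facts. First, let $B$ have radius $r$, with $2B\subset U$. If $w$ is harmonic and $|\nabla w|\le A$ in $2B$, then
$$
\mu^\pm(B)\le CAr^n+Cr^{-2}\int_{2B}|u-w|. \tag{2.1}
$$
The first term can be omitted if $w$ has no zero in $2B$. Indeed, for a standard cutoff $\phi$ we have $\mu^\pm(B)\le\int u^\pm\Delta\phi$, and $|u^\pm-w^\pm|\le|u-w|$ a.e. The integral $\int w^\pm\Delta\phi$ vanishes if $w$ has no zero, and is at most $CAr^n$ otherwise.

Second, let $B$ be admissible and $X\subset B$. Then
$$
\mu^+(X)=\mu^-(X)=1,\quad \mu^+(B)\le M\le\tfrac1{2\varepsilon}\quad\Longrightarrow\quad|\nu|(B)\le3M^2\varepsilon. \tag{2.2}
$$
To see this, put $b^\pm=\mu^\pm(B)$. By (1.1), $|1/b^+-1/b^-|\le\varepsilon$. So $b^-\le2M$, and $|\nu|(B)\le b^+\varepsilon+|b^+-b^-|\le 3M^2\varepsilon$.

Third, on a ball of radius comparable to $1$, and for $\alpha\le1$,
$$
[f]_{C^{1/2}}\lesssim1,\quad\|f\|_{L^1}\lesssim\alpha\quad\Longrightarrow\quad\|f\|_\infty\lesssim\alpha^{1/(2n+3)}. \tag{2.3}
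$$
This follows from $|f|\lesssim\rho^{1/2}+\alpha\rho^{-n-1}$ for $\rho\le1$.

**Lemma 1.** *There is $\varepsilon_0(n)\in(0,1/8)$ such that the following holds for every $\varepsilon$-pair with $\varepsilon\le\varepsilon_0$. The functions $u^\pm$ are continuous and vanish on $F$. For admissible $B=B(x,r)$,*
$$
\mu^\pm(B(x,\rho))\le C(\rho/r)^{n-1/2}\mu^\pm(B)\qquad(\rho\le r), \tag{2.4}
$$
$$
|u^\pm(y)-u^\pm(z)|\le Cr^{1-n}\mu^\pm(B)\,(|y-z|/r)^{1/2}\qquad(y,z\in\tfrac12B). \tag{2.5}
$$
*If $B=B_1$ and $\mu^\pm(B_1)=1$, there is a harmonic function $H$ in $B_1$ with*
$$
\sup_{B_{1/2}}|u-H|\le C\varepsilon^{1/(2n+3)}. \tag{2.6}
$$

*Proof.* Normalize so that $B=B_1$ and $\mu^\pm(B_1)=1$. Write $u^\pm=\Phi_\pm-\mathcal G\mu^\pm$, where $\mathcal G$ is the Green potential of $B_1$ and $\Phi_\pm\ge0$ are harmonic. Put $H=\Phi_+-\Phi_-$. Since $\|\mathcal G\lambda\|_{L^1}\le C|\lambda|(B_1)$, we have $\|u-H\|_{L^1(B_1)}\le C\varepsilon$.

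Because $u^+u^-=0$, we have $\min(\Phi_+,\Phi_-)\le\mathcal G\mu^++\mathcal G\mu^-$ a.e. By Harnack's inequality, one of $\Phi_\pm$ is at most $C$ on $B_{3/4}$. So $H$ has a one-sided bound there. If $H$ has a zero in $B_{1/4}$, Harnack's inequality then gives $|\nabla H|\le C$ in $B_{1/4}$. Whether or not it has one, (2.1) yields
$$
\mu^\pm(B_\theta)\le C\theta^n+C\varepsilon\theta^{-2}\qquad(\theta\le1/8).
$$
Choose $\theta$, and then $\varepsilon_0$, so that the right side is at most $\theta^{n-1/2}$. Iteration proves (2.4).

Applying (2.4) at points of $F\cap B_{3/4}$ shows that $\mu^\pm|_{B_{3/4}}$ gives mass at most $C\rho^{n-1/2}$ to every ball of radius $\rho$. The usual dyadic estimate for potentials gives $\|\mathcal G\mu^\pm\|_{C^{1/2}(B_{1/2})}\le C$. Thus $u^\pm$ are continuous near $F$, and elsewhere they are harmonic.

If $u^+(y)>0$, then $u^-$ vanishes near $y$, so $y\notin F$. By symmetry, both functions vanish on $F$. Hence $\Phi_\pm(0)=\mathcal G\mu^\pm(0)\le C$, and Harnack's inequality gives (2.5). Finally, (2.6) follows from (2.3). ∎

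**Lemma 2.** *Let $u_j^\pm$ be $\varepsilon_0$-pairs in $B_{R_j}$, where $R_j\to\infty$, $0\in F_j$ and $\mu_j^+(B_1)=1$. Suppose that for every $R$,*
$$
\limsup_j\mu_j^+(B_R)<\infty,\qquad|\nu_j|(B_R)\to0.
$$
*Then a subsequence of $u_j$ converges locally uniformly to a nonconstant entire harmonic function $w$, and $F_j\to\{w=0\}$ locally in the Hausdorff sense. If the sets $F_j$ are $\kappa$-porous, so is $\{w=0\}$.*

*Proof.* Compactness follows from (2.5). The limit is harmonic and vanishes at $0$. It is nonzero because (2.1) gives $1\le C\int_{B_2}|u_j|$.

Limits of points of $F_j$ are zeros of $w$. On a connected set missing $F_j$, the function $u_j$ cannot change sign, by the strong minimum principle for $u_j^\pm$. On the other hand, $w$ changes sign near each of its zeros. So a limit of balls missing $F_j$ contains no zero of $w$. This proves both remaining claims. ∎

## 3. Two sources of doubling

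### Porosity

The next proof uses a maximum of Wiman–Valiron type.

**Lemma 3.** *An entire harmonic function $w$ whose zero set is $\kappa$-porous in $\mathbb R^{n+1}$ is a polynomial.*

*Proof.* Otherwise, by Liouville's theorem, there are dilates $w_j=w(r_j\,\cdot)$ with $\sup_{B_2}|w_j|>3^j\sup_{B_1}|w_j|$. Let $x_j$ maximize $(3-|y|)^j|w_j(y)|$ on $\overline B_3$. Then $1<|x_j|<3$. Rotate so that $x_j$ lies on the positive last axis, and put
$$
s_j=(3-|x_j|)/j,\qquad v_j(y)=w_j(x_j+s_jy)/w_j(x_j).
$$
For $y=(y',t)$ in a bounded set, maximality gives $|v_j(y)|\le(1-(t+o(1))/j)^{-j}$. So a subsequence converges to an entire harmonic function $v$ with
$$
v(0)=1,\qquad|v(y',t)|\le\exp t.
$$
As in Lemma 2, its zero set is $\kappa$-porous.

The function $v$ extends holomorphically to $\mathbb C^{n+1}$. For fixed $t$, the function $(y',\tau)\mapsto v(y',t+i\tau)$ solves the wave equation. By interior estimates, the derivatives of order $l$ of its Cauchy data are bounded by $C_l\exp t$. The Kirchhoff–Poisson formulas give
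$$
|v(y',t+i\tau)|\le C(1+|\tau|)^C\exp t.
$$
Hence $z\mapsto\exp(-z)v(y',z)$ is a polynomial. It is bounded on $\mathbb R$, so it is constant. Thus $\partial_tv=v$.

At the center of a zero-free ball of radius $\rho$, however, $|\nabla v|\le C|v|/\rho$. Porosity supplies such balls with $\rho$ arbitrarily large, a contradiction. ∎

**Proposition 4.** *There are $\varepsilon>0$ and $D$, depending on $n$ and $\kappa$, such that $\mu^+$ is $D$-doubling for every $\varepsilon$-pair with $\kappa$-porous $F$.*

*Proof.* Otherwise, for each large $j$ there are a $(1/j)$-pair with $\kappa$-porous $F$ and a ball $B$ centered on $F$ such that $4B\subset U$ and $\mu^+(2B)>3^j\mu^+(B)$. We mostly suppress the index $j$.

*Step 1: choice of a radius.* By (2.4), points and intersections of distinct spheres are $\mu^+$-null. So only countably many spheres carry mass, while every ball centered on $F$ contains uncountably many points of $F$. Move the center of $B$ slightly within $F$ and rescale. Writing $m^\pm(t)=\mu^\pm(B_t)$, we may assume that
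$$
0\in F,\quad\overline B_3\subset U,\quad m^+\text{ is continuous on }[0,3],\quad m^+(2)>3^jm^+(1/2).
$$
A maximum point $t_0$ of $(3-t)^jm^+(t)$ on $[0,3]$ lies in $(1/2,3)$. Dilate by $j/(3-t_0)$, so that $t_0$ becomes a radius $T\ge j/5$ and $\overline B_{T+j}\subset U$. Normalize so that $m^\pm(T)=1$. Maximality says that $m^+(T+\tau)\le(1-\tau/j)^{-j}$ for $-T\le\tau<j$. In particular,
$$
m^+(T+R)\le4^R\quad(0\le R\le j/2),\qquad m^+(T-\tau)\le(1+\tau/6)^{-6}\quad(0\le\tau\le T). \tag{3.1}
$$
By (2.2), for every fixed $R$,
$$
|\nu|(B_{T+R})\to0\quad\text{as }j\to\infty. \tag{3.2}
$$

*Step 2: a bound inside $B_T$.* Choose $T=T_0>T_1>\cdots$ with $m^+(T_l)=8^{-l}$. Condition (1.1) on $B_{T_l}$ gives $m^-(T_{l+1})\le\frac14m^-(T_l)$. Therefore $m^-\le4(m^+)^{2/3}$ on $[0,T]$, and
$$
m^\pm(T-\tau)\le C(1+\tau)^{-4}.
$$
For $\rho\le T/2$, (2.4) then gives $m^\pm(\rho)\le C(\rho/T)^{n-1/2}T^{-4}$.

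Since $u^\pm(0)=0$, Jensen's formula reads $\int_{\partial B_t}u^\pm=\int_0^t(t/\rho)^nm^\pm(\rho)\,d\rho$. Integrating in $t$ and using the two bounds above, we get
$$
\int_{B_T}u^\pm\le\int_0^T(T-\rho)(T/\rho)^nm^\pm(\rho)\,d\rho\le C. \tag{3.3}
$$

*Step 3: choice of a point.* Let $\lambda$ be the probability measure $\mu^+|_{B_T}$. For any finite positive measure $\xi$ and any $R\ge1$,
$$
\int\frac{\xi(B(x,R))}{\lambda(B(x,1))}\,d\lambda(x)\le CR^{n+1}\|\xi\|.
$$
This follows from Fubini's theorem, on partitioning a ball of radius $R$ into $CR^{n+1}$ sets of diameter less than $1$.

For each $R\in\{1,2,4,\dots\}$ with $R\le j/2$, apply this to the three measures
$$
|u|\,dy|_{B_T},\qquad \mu^+|_{B_{T+R}},\qquad |\nu|\big|_{B_{T+R}}.
$$
The sum of $R^{-1/2}$ over dyadic $R$ converges. So Chebyshev's inequality provides a single point $x_j\in F\cap B_T$ such that, with $a=\mu^+(B(x_j,1))$ and for all these $R$,
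$$
\int_{B(x_j,R)\cap B_T}|u|\le CR^{n+3/2}a,\qquad \mu^+(B(x_j,R))\le CR^{n+3/2}4^Ra,
$$
$$
|\nu|(B(x_j,R))\le CR^{n+3/2}\,|\nu|(B_{T+R})\,a.
$$

By (3.2) and Lemmas 2 and 3, a subsequence of $a^{-1}u(x_j+\cdot)$ converges to a nonconstant polynomial $w$. The ball $B_T-x_j$ contains a ball of radius $T/2$ with $0$ on its boundary, and $T\to\infty$. Passing to a further subsequence, we obtain a half-space $\Pi$, with $0\in\partial\Pi$, such that
$$
\int_{\Pi\cap B_R}|w|\le CR^{n+3/2}\qquad(R=1,2,4,\dots).
$$
For a nonconstant polynomial the left side grows at least like $R^{n+2}$. This is a contradiction. ∎

### Finite order of vanishing

**Proposition 5.** *Let $m\geq1$ be an integer and $s=n+m-\frac12$. If $\varepsilon$ is small in terms of $n$ and $m$, then for every $\varepsilon$-pair, $\mu^+$ is doubling near each $x\in F$ with $\limsup_{r\to0}r^{-s}\mu^+(B(x,r))=\infty$.*

*Proof.* Constants here may depend on $m$. We first find $\theta\in(0,1/8)$ with the following three-balls property for admissible $B$:
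$$
\mu^+(\theta B)\ge\theta^s\mu^+(B)\quad\Longrightarrow\quad\mu^+(\theta^2B)\ge\theta^s\mu^+(\theta B). \tag{3.4}
$$
Normalize so that $B=B_1$ and $\mu^\pm(B_1)=1$. Put $a=\theta^{1-n}\mu^+(B_\theta)$, so that $a\ge\theta^{m+1/2}$. Let $Q$ be the Taylor polynomial of degree $m$ at $0$ of the function $H$ in (2.6). If $\varepsilon$ is small in terms of $\theta$, then
$$
\sup_{B_\rho}|u-Q|\le C\rho^{m+1}\qquad(\theta^2/2\le\rho\le1/4).
$$
By (2.1), $\sup_{B_{2\theta}}|u|\gtrsim a$. For small $\theta$ we deduce successively that
$$
\sup_{B_{2\theta}}|Q|\gtrsim a,\qquad\sup_{B_{\theta^2/2}}|Q|\gtrsim\theta^ma,\qquad\sup_{B_{\theta^2/2}}|u|\gtrsim\theta^ma.
$$
Now (1.1) and (2.5) give
$$
2\mu^+(B_{\theta^2})+\varepsilon\ge(\mu^++\mu^-)(B_{\theta^2})\gtrsim\theta^{n+m-1}\mu^+(B_\theta).
$$
Choosing $\theta$ and then $\varepsilon$ small proves (3.4).

The hypothesis at $x$ gives arbitrarily small $r$ with $\mu^+(B(x,\theta r))>\theta^s\mu^+(B(x,r))$. After decreasing $r$ slightly, the same inequality holds at every $y\in F$ close to $x$. By (3.4) it then holds at all such $y$ for all radii $\theta^lr$. So $\mu^+$ is doubling near $x$, with constant $\theta^{-2s}$. ∎

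## 4. Ahlfors regularity

For a finite signed measure $\lambda$ on $\mathbb R^{n+1}$, put
$$
\mathcal R_\rho\lambda(x)=\int_{|x-y|\ge\rho}\nabla E(x-y)\,d\lambda(y),\qquad S_r\lambda(x)=\sup_{\rho\ge r}\Big(|\mathcal R_\rho\lambda(x)|+\frac{|\lambda|(B(x,\rho))}{\rho^n}\Big),
$$
and $S\lambda=\sup_{r>0}S_r\lambda$. The standard kernel estimates give
$$
S_r\lambda(x)\le CS_r\lambda(z)\qquad\text{if }|x-z|\le2r. \tag{4.1}
$$

We use the following known inequality. If $\Gamma$ is a Lipschitz graph or a uniformly rectifiable set, then
$$
\mathcal H^n(\{x\in\Gamma:S\lambda(x)>t\})\le C\|\lambda\|/t. \tag{4.2}
$$
Here $C$ depends only on $n$ and the constants of $\Gamma$, and $\lambda$ need not be supported on $\Gamma$. It follows from the $L^2$ boundedness of the Riesz transform on $\Gamma$ (see [DS]) and the weak type estimates for measures in [To1, Chapter 2].

We also use that the critical set of a nonconstant harmonic function $w$ is $\mathcal H^n$-null. Indeed, at each critical point some derivative $\partial^\alpha w$ has zero gradient and a nonzero Hessian. That Hessian is traceless, so it has rank at least two. The critical set therefore lies in countably many $(n-1)$-manifolds.

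**Lemma 6.** *There is $\delta_0(n)>0$ with the following property. Let $u^\pm$ be an $\varepsilon_0$-pair in a neighborhood of $\overline B_{20}$, let $e$ be a unit vector, and suppose*
$$
\sup_{y\in B_{20}}|u(y)-y\cdot e|\le\delta_0,\qquad|\nu|(B_{20})\le\delta_0.
$$
*Then $F\cap B_1$ is covered by a Borel set $G\subset F$ and countably many balls $B(x_i,r_i)$, with $x_i\in F\cap B_1$, such that:*

1. *$G$ lies in a $1$-Lipschitz graph, and $\mu^\pm(B(x,r))\le Cr^n$ for $x\in G$ and $r\le1$;*
2. *$\mu^\pm(B(x_i,r_i))\le Cr_i^n$ and $\sum_i r_i^n\le C|\nu|(B_{20})$.*

*Proof.* Put $\lambda=\nu|_{B_{20}}$. In $B_{20}$ write $u=H+E*\lambda$ with $H$ harmonic. Then $\|H-y\cdot e\|_{L^1(B_{20})}\le C\delta_0$, so $|\nabla H-e|\le C\delta_0$ on $B_{11}$.

We will fix a small dimensional constant $\alpha$, and then take $\delta_0\ll\alpha$. For $x\in F\cap B_1$ define
$$
r(x)=\inf\{r>0:S_r\lambda(x)\le\alpha\}.
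$$
Since $S_r\lambda\le C\delta_0r^{-n}$, we have $r(x)\le1$. We claim that if $B=B(x,r)$ and $r(x)<r\le10$, then
$$
\mu^\pm(\tfrac12B)\le Cr^n,\qquad|u(y)-(y-x)\cdot e|\le r/100\quad(y\in\tfrac14B). \tag{4.3}
$$

To prove this, split $\lambda$ into its parts inside and outside $2B$. The mean of $|\nabla E*(\lambda|_{2B})|$ over $B$ is at most $C\alpha$. On $B$, the function $\nabla E*(\lambda|_{(2B)^c})$ differs from $\mathcal R_{2r}\lambda(x)$ by at most $C\alpha$. So the mean of $|\nabla u-e|$ over $B$ is at most $C\alpha$. Poincaré's inequality gives an affine function $\ell(y)=(y-x)\cdot e+b$ with
$$
\int_B|u-\ell|\le C\alpha r^{n+2}.
$$
The first part of (4.3) follows from (2.1). Then (2.5) and (2.3) give $|u-\ell|\le C\alpha^{1/(2n+3)}r$ on $\frac14B$. Since $u(x)=0$, the same bound holds for $|b|$. Taking $\alpha$ small proves (4.3).

Let $G=\{x\in F\cap B_1:r(x)=0\}$. By Vitali's lemma, choose $x_i\in (F\cap B_1)\setminus G$ so that the balls $B(x_i,r(x_i))$ are disjoint and the balls of radii $r_i=5r(x_i)$ cover $(F\cap B_1)\setminus G$. All the asserted bounds for $\mu^\pm$ follow from (4.3).

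Distinct points $x,y\in G\cup\{x_i\}$ satisfy $|x-y|\ge\min(r(x),r(y))$. Applying (4.3) with $r=5|x-y|$ gives $|(x-y)\cdot e|\le|x-y|/20$. Hence $G\cup\{x_i\}$ lies in a $1$-Lipschitz graph $\Gamma$ over $e^\perp$.

Finally, $S_{r(x_i)/2}\lambda(x_i)>\alpha$. By (4.1), $S\lambda>c\alpha$ throughout $B(x_i,r(x_i))$. These balls are disjoint and centered on $\Gamma$, so (4.2) gives
$$
\sum_ir_i^n\le C\mathcal H^n(\Gamma\cap\{S\lambda>c\alpha\})\le C\|\lambda\|.\qquad∎
$$

In the next lemma it is essential that $\Lambda$ does not depend on $\eta$.

**Lemma 7.** *There is $\Lambda=\Lambda(n,D)\ge1$ such that for each $\eta\in(0,1)$ there are $\varepsilon>0$ and $K\ge4$ with the following property. Let $u^\pm$ be an $\varepsilon$-pair in $B_K$, with $0\in F$, $\mu^\pm(B_1)=1$, and $\mu^+$ $D$-doubling. Then each set $B_1\cap\{u^\pm>0\}$ contains a ball of radius $1/K$. Moreover, $F\cap B_1$ is covered by a Borel set $G\subset F\cap B_1$ and countably many balls $B(x_i,r_i)$, with $x_i\in F\cap B_2$, such that:*

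1. *$\mathcal H^n(G)\le K$, and $\limsup_{r\to0}r^{-n}\mu^\pm(B(x,r))\le\Lambda$ for $x\in G$;*
2. *$\mu^\pm(B(x_i,r_i))\le\Lambda r_i^n$ and $\sum_ir_i^n\le\eta$.*

*Proof.* Fix $\eta$, and consider any sequence of such pairs with $\varepsilon=1/j$ and $K=j$. It suffices to prove the conclusions along a subsequence, with $\Lambda$ depending only on $n$ and $D$.

By doubling and (2.2), Lemma 2 applies. So $u_j\to w$ along a subsequence, and (2.5) gives $|\nabla w|\le A=A(n,D)$ on $B_5$. The corkscrew balls exist for large $j$ because $w$ changes sign in $B_1$.

Let $Z=\{w=0\}\cap\overline B_1$. Cover $Z\cap\{\nabla w=0\}$ by finitely many balls $B(z,\rho)$ centered on $Z$, with $\sum(2\rho)^n\le\eta/2$. Call these balls *singular*. Cover the compact remainder of $Z$ by finitely many *regular* balls $B(z,\rho)$, where $z\in Z$, $\nabla w(z)\ne0$, $\rho<1$, and
$$
|w(z+\rho y)-\rho\nabla w(z)\cdot y|\le\tfrac12\delta_0\rho|\nabla w(z)|\qquad(y\in B_{20}).
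$$
For large $j$, the two families cover $F_j\cap B_1$.

Replace each singular ball by $B(z_j,2\rho)$, where $z_j\in F_j$ and $z_j\to z$. By (2.1), its $\mu_j^\pm$-measure is at most $CA\rho^n+o(1)$.

For each regular ball and large $j$, apply Lemma 6 to $u_j(z+\rho\,\cdot)/(\rho|\nabla w(z)|)$. After scaling back, its density bounds are at most $CA$. The sum of the $n$th powers of the resulting radii tends to zero, because $|\nu_j|(B_{21})\to0$. The sets $G$ lie in a fixed finite number of $1$-Lipschitz graphs, so their total measure in $B_1$ is bounded independently of $j$.

Collecting these sets and balls proves the lemma, with $\Lambda=C(A+1)$. ∎

**Proof of Theorem C.** By Proposition 4, we may assume that $\mu^+$ is $D$-doubling. Apply Lemma 7 with $\eta=\min(4^{-n},\frac12\Lambda^{-p})$, and normalize so that $B=B_1$ and $\mu^\pm(B_1)=1$.

The lemma gives the two corkscrew balls. Every segment joining them meets $F$, so orthogonal projection gives $\sigma(B_1)\ge c$.

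The balls produced by Lemma 7 have $r_i\le1/4$, so $B(x_i,Kr_i)\subset B_K$. We can therefore apply the lemma to each of them, after renormalizing both phases, and iterate. This gives families $\mathcal B_0=\{B_1\},\mathcal B_1,\dots$ such that
$$
\sum_{B'\in\mathcal B_l}r(B')^n\le\eta^l,\qquad\mu^\pm(B')\le\Lambda^lr(B')^n\quad(B'\in\mathcal B_l).
$$
Let $G_l$ be the union of the sets $G$ associated with the balls of $\mathcal B_l$. Then $\mathcal H^n(G_l)\le K\eta^l$. The upper densities of $\mu^\pm$ on $G_l$ are at most $\Lambda^{l+1}$, so $\mu^\pm|_{G_l}\le C\Lambda^{l+1}\mathcal H^n|_{G_l}$.

The set $(F\cap B_1)\setminus\bigcup_lG_l$ is covered by every family $\mathcal B_l$. It is null for $\mathcal H^n$ and for $\mu^\pm$, because $\Lambda\eta\le1/2$. Hence $\mu^\pm\ll\sigma$ in $B_1$, and
$$
\sigma(B_1)\le K\sum_l\eta^l\le2K,\qquad\int_{B_1}(k^\pm)^p\,d\sigma\le C^pK\sum_l\Lambda^{(l+1)p}\eta^l\le 2C^pK\Lambda^p.\qquad∎
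$$

**Proof of Theorem B.** Let $u^\pm$ be the Green functions, extended by zero and upper regularized. They vanish off $\Omega^\pm$ except on a polar set. Away from the poles they are subharmonic, with $\Delta u^\pm=\omega^\pm$.

Both measures have support $F$. For example, if $\omega^+(B)=0$ for a small ball centered on $F$, then $u^+$ would be harmonic in $B$, positive on $B\cap\Omega^+$ and zero on $B\cap\Omega^-$, which is impossible. So for every $\varepsilon>0$, the functions $u^\pm$ form an $\varepsilon$-pair in all sufficiently small balls centered on $F$. By Lemma 1, $\{u^\pm>0\}=\Omega^\pm$.

Proposition 5 gives (i)⇒(iii), and the converse is immediate. Proposition 4 gives (ii)⇒(iii). Theorem C gives (iii)⇒(iv) and the other local conclusions. The implication (iv)⇒(ii) is standard, since $n<n+1$.

Condition (iv) is open. By differentiation of measures, (i) holds $\omega^+$-a.e. with $s=n+1$. Since (iv) is symmetric in the two domains, it also holds $\omega^-$-a.e.

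If (iv) holds everywhere, compactness of $F$ makes all the estimates global. An Ahlfors regular boundary with two-sided corkscrews is uniformly rectifiable [DJ]. Doubling and the reverse Hölder inequality give $\omega^\pm\in A_\infty(\sigma)$. ∎

## 5. Proof of Theorem A

Constants may now depend on the domains. The measures $\omega^\pm$ are doubling [JK2].

We first note that (a) is equivalent to $\gamma_*=0$. One direction is the John–Nirenberg inequality. Conversely, if $\gamma_*=0$, Theorem B gives $\omega^\pm\in A_\infty(\sigma)$, so $h\in A_\infty(\omega^+)$. Thus $\log(h/h_B)$ is uniformly bounded in $L^2(\omega^+|_B/\omega^+(B))$. It tends to zero in measure, uniformly as $r(B)\to0$, and hence also in $L^1$. This gives (a).

Theorem B now shows that (a) implies the chord-arc condition. So in both directions we may assume that $\Omega^\pm$ are chord-arc. Then $F$ is uniformly rectifiable, $\omega^\pm=k^\pm\sigma$ [DJ], and $\nabla 1_{\Omega^+}=N\sigma$.

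Given $x_j\in F$ and $r_j\to0$, put $\Omega_j^\pm=(\Omega^\pm-x_j)/r_j$. Let $u_j^\pm$ be the rescaled Green functions, normalized by $\mu_j^\pm(B_1)=1$. Define $F_j,\sigma_j,N_j,k_j^\pm$ accordingly. For a nonconstant harmonic polynomial $P$ and any $R$,
$$
\lim_{\tau\to0}\,\sup_j\sigma_j(B_R\cap\{|\nabla P|<\tau\})=0. \tag{5.1}
$$
Indeed, the critical set of $P$ in $\overline B_R$ can be covered by finitely many balls with $\sum r^n$ arbitrarily small, and the measures $\sigma_j$ are uniformly Ahlfors regular.

**Lemma 8.** *For $\sigma$-a.e. $x$, we have $r^{-1}u^\pm(x+ry)\to k^\pm(x)(y\cdot N(x))^\pm$ in $L^1_{\rm loc}$ as $r\to0$.*

*Proof.* Let $x$ be a point of the reduced boundary at which $k^+$ has a Lebesgue point, and put $v_r=r^{-1}u^+(x+r\,\cdot)$. Then $\Delta v_r$ converges weakly to $k^+(x)\mathcal H^n|_{N(x)^\perp}$.

In $B_R$, the least harmonic majorant of $v_r$ equals the Green potential of $\Delta v_r$ on an exterior corkscrew ball inside $B_{R/2}$. By Harnack's inequality, the $v_r$ are locally uniformly bounded. Being subharmonic, they are precompact in $L^1_{\rm loc}$.

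Any limit differs from $k^+(x)(y\cdot N(x))^+$ by a harmonic function that vanishes on a half-space, and hence everywhere. The proof for $u^-$ is the same. ∎

### (a) implies (b)

Take any $x_j\in F$ and $r_j\to0$. By Lemma 2 and (2.2), a subsequence of $u_j$ converges to a nonconstant entire harmonic function $P$ with $P(0)=0$. Doubling and (2.5) show that $P$ is a polynomial of degree at most $d$, where $d$ depends only on the doubling constant. Since $\{P=0\}$ has zero volume,
$$
|(\Omega_j^+\triangle\{P>0\})\cap B_1|\to0.
$$

In $B_2$ write $u_j=H_j+E*\lambda_j$, where $\lambda_j=\nu_j|_{B_2}$. Then $\|\lambda_j\|\to0$, and $\nabla H_j\to\nabla P$ uniformly on $B_1$.

Let $\phi_r\ge0$ be a radial mollifier. By Newton's theorem, $\nabla(E*\lambda_j*\phi_r)(x)$ is an average of the truncations $\mathcal R_\rho\lambda_j(x)$. Letting $r\to0$ and using Lemma 8, we obtain
$$
\big|\tfrac12(k_j^++k_j^-)N_j-\nabla H_j\big|\le S\lambda_j\qquad\sigma_j\text{-a.e. in }B_1.
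$$

Fix $\tau\in(0,1)$. By (4.2) on $F_j$, we have $|\frac12(k_j^++k_j^-)N_j-\nabla P|\le\tau^2$ in $B_1$ outside a set of $\sigma_j$-measure $o(1)$. At such points, $|\nabla P|\ge\tau$ implies $|N_j-N_P|\le2\tau$. Together with (5.1), this gives $\int_{B_1}|N_j-N_P|\,d\sigma_j\to0$.

Thus $\mathrm{ex}_d(x_j,r_j)\to0$ along a subsequence of every sequence, which proves (b).

### A lower bound for the Poisson kernel

The next lemma is a one-scale version of the Lipschitz approximation argument of Semmes and Kenig–Toro (see [KT1]). Write $y=(y',t)$ and $e=e_{n+1}$.

**Lemma 9.** *Let $\Omega$ be the image of $\Omega^+$ or $\Omega^-$ under a similarity with sufficiently large dilation factor, and suppose $0\in\partial\Omega$. Let $\sigma$ and $N$ be its surface measure and inner normal. Let $v$ be a positive multiple of its Green function, with $\Delta v=k\sigma$ in $B_{100}$. For every $\eta>0$ there is $\delta>0$, depending only on $n$, $\eta$ and the chord-arc constants, such that*
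$$
\sup_{B_{100}}|v-t^+|+\int_{B_{100}}|N-e|\,d\sigma\le\delta\quad\Longrightarrow\quad\int_{B_1}(1-k)^+\,d\sigma\le\eta.
$$

*Proof. Step 1: a height bound.* Given $\alpha\in(0,1/100)$, there is $\beta>0$ with the following property. If $x\in\partial\Omega$, $r\le10$ and
$$
\int_{B(x,2r)}|N-e|\,d\sigma\le\beta r^n, \tag{5.2}
$$
then points of $B(x,r)$ with $(y-x)\cdot e>\alpha r$ lie in $\Omega$, and those with $(y-x)\cdot e<-\alpha r$ lie outside $\overline\Omega$.

To see this, take a sequence of such configurations with $\beta\to0$, rescaled so that $x=0$ and $r=1$. By BV compactness, a subsequence of the indicator functions converges in $L^1(B_2)$. The gradient of the limit is $e$ times a nonnegative measure, so the limit is the indicator of some set $\{t>b\}$. By the two-sided corkscrew condition, all limits in $B_2$ of boundary points lie on $\{t=b\}$. In particular $b=0$, and the assertion follows.

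*Step 2: an inner Lipschitz domain.* Let $G$ be the compact set of $x\in\partial\Omega\cap\overline B_1$ satisfying (5.2) for all $r\le10$. The maximal theorem gives $\sigma(B_1\setminus G)\le C\delta/\beta$. Take $\delta\le\min(\alpha,\beta)$ so small that $G\ne\emptyset$. Step 1 at the origin, with $r=2$, gives $|x_{n+1}|\le2\alpha$ on $G$. Put
$$
\varphi(y')=\min_{x\in G}\big(x_{n+1}+2\alpha|y'-x'|\big),\qquad W=\{|y'|<3,\ \varphi(y')<t<3\}.
$$
The function $\varphi$ is $2\alpha$-Lipschitz, and $|\varphi|\le10\alpha$ for $|y'|\le3$.

Each $y\in W$ satisfies $(y-x)\cdot e>\alpha|y-x|$ for some $x\in G$. Step 1, with $r$ slightly larger than $|y-x|$, gives $W\subset\Omega$. Since $\varphi(x')\le x_{n+1}$ on $G$ and $G\cap\Omega=\emptyset$, the set $G$ lies on the graph of $\varphi$.

*Step 3: a barrier.* Let $f$ be harmonic in $W$ with boundary values $\min(t,10\alpha)$. On $\partial W$ we have $t-f=(t-10\alpha)^+\le v$. So $t-f\le v$ in $W$.

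The tangential gradient of these boundary values is at most $2\alpha$ on the bottom. It is at most $1$ on a lateral strip of area $C\alpha$, and it vanishes elsewhere. The $L^2$ regularity estimate in Lipschitz domains [JK1, Ve] therefore bounds the nontangential maximal function of $\nabla f$:
$$
\|(\nabla f)^*\|_{L^2(\partial W)}\le C\|f\|_{W^{1,2}(\partial W)}\le C\alpha^{1/2}.
$$

For $x\in G$ we have $f(x)=x_{n+1}$. Hence $v(x+se)\ge s(1-(\nabla f)^*(x))$ for small $s>0$. Lemma 8 and the sub-mean value inequality give $\limsup_{s\to0}v(x+se)/s\le k(x)$ a.e. So $(1-k)^+\le(\nabla f)^*$ a.e. on $G$, and
$$
\int_{B_1}(1-k)^+\,d\sigma\le C\alpha^{1/2}+C\delta/\beta.
$$
Choose $\alpha$ and then $\delta$ small. ∎

### (b) implies (a)

Take any $x_j\in F$ and $r_j\to0$. It suffices to show that $\gamma(B(x_j,r_j))\to0$ along a subsequence. We use two standard facts about two-sided NTA domains.

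- Along a subsequence, $u_j^\pm\to u_\infty^\pm$ locally uniformly. The sets $\Omega_\infty^\pm=\{u_\infty^\pm>0\}$ are complementary unbounded NTA domains with common boundary, and $u_\infty^\pm$ is harmonic in $\Omega_\infty^\pm$ [KT3, §4].
- In such a domain, a positive harmonic function vanishing continuously on the boundary is unique up to a constant factor [KT2, Lemma 3.7].

*Identifying the limit.* Apply (b) at radii $R_jr_j$, with $R_j\to\infty$ sufficiently slowly. This gives nonconstant harmonic polynomials $P_j$ of degree at most $d$, with $P_j(0)=0$, such that
$$
|(\Omega_j^+\triangle\{P_j>0\})\cap B_{R_j}|+\int_{B_{R_j}}|N_j-N_{P_j}|\,d\sigma_j\to0.
$$
After normalizing and passing to a subsequence, $P_j\to P\not\equiv0$. Using (5.1), we get for every $R$
$$
|(\Omega_j^+\triangle\{P>0\})\cap B_R|+\int_{B_R}|N_j-N_P|\,d\sigma_j\to0. \tag{5.3}
$$
Thus $\pm P\ge0$ on $\Omega_\infty^\pm$, and $P=0$ on their common boundary. The minimum principle and uniqueness give $u_\infty^\pm=c_\pm P^\pm$ with $c_\pm>0$. In particular, $\sup_{F_j\cap B_2}|P|\to0$.

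Put $g_j=k_j^+-c_+|\nabla P|$. We show that $\int_{B_1}|g_j|\,d\sigma_j\to0$.

*Weak convergence.* For $\phi\in C_c^\infty$, (5.3) and the divergence theorem give
$$
\int\phi|\nabla P|\,d\sigma_j=\int\phi\nabla P\cdot N_j\,d\sigma_j+o(1)=-\int_{\Omega_j^+}\nabla\phi\cdot\nabla P+o(1)\longrightarrow\int P^+\Delta\phi.
$$
Also $\int\phi k_j^+\,d\sigma_j=\int u_j^+\Delta\phi\to c_+\int P^+\Delta\phi$. Therefore
$$
\int\phi g_j\,d\sigma_j\to0. \tag{5.4}
$$

*The negative part.* Fix $\tau,\eta>0$, and let $X_j=F_j\cap B_2\cap\{|\nabla P|\ge\tau\}$. For $x\in X_j$ and a fixed $\rho\ll\tau$, consider
$$
v(y)=\frac{u_j^+(x+\rho y)}{c_+\rho|\nabla P(x)|},\qquad e=N_P(x).
$$
By Taylor's formula and (5.3), the quantity in the hypothesis of Lemma 9 is at most $C_P\,\rho/\tau+o(1)$, uniformly in $x\in X_j$. So for small $\rho$ and large $j$,
$$
\int_{B(x,\rho)}g_j^-\,d\sigma_j\le C_P(\eta+\rho)\rho^n.
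$$
By Ahlfors regularity, $C\rho^{-n}$ such balls cover $X_j$. On $(F_j\cap B_2)\setminus X_j$ we have $g_j^-\le c_+\tau$. Letting $j\to\infty$, then $\rho\to0$, and then $\eta,\tau\to0$, we obtain
$$
\int_{B_2}g_j^-\,d\sigma_j\to0.
$$

*Conclusion.* Use $|g_j|=g_j+2g_j^-$ and (5.4) with $1_{B_1}\le\phi\le1_{B_2}$. This gives $\int_{B_1}|g_j|\,d\sigma_j\to0$. The same argument applies to $\Omega^-$ and $-P$, so
$$
\int_{B_1}\big|k_j^\pm-c_\pm|\nabla P|\big|\,d\sigma_j\to0.
$$
Both $k_j^+$ and $k_j^-$ have integral $1$ on $B_1$, which forces $c_+=c_-$. Hence
$$
\gamma(B(x_j,r_j))=\int_{B_1}|k_j^+-k_j^-|\,d\sigma_j\to0.
$$
This proves Theorem A. ∎

**The flat case.** If $\Omega^+$ is sufficiently Reifenberg flat and (a) holds, then it is vanishing Reifenberg flat [KT3]. Every limit $P$ above then has a hyperplane as its zero set, so it is linear, and (b) holds with $d=1$. For two-sided chord-arc domains, (b) with $d=1$ is equivalent to $N\in\mathrm{VMO}(\sigma)$, because Step 1 of Lemma 9 controls the volume term. This recovers the Tolsa–Toro equivalence.
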